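\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\B{{\mathbb B}}\def\F{{\mathbb F}}
\def\cG{{\mathcal G}}\def\cS{{\mathcal S}}\def\cJ{{\mathcal J}}
\def\<{{\langle}}\def\>{{\rangle}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\CS}{CS}\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\large\bf DECONFINEMENT AND FRACTIONAL STATISTICS\\ \smallskip IN COMPACT LATTICE QED$_3$ WITH CHERN FERMIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
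\maketitle

\begin{abstract}
\noindent
Wilson loops are studied in three dimensional compact $U(1)$ lattice gauge theory with the Villain action. The gauge field is coupled to two flavors of massive fermions of charges $\pm q$, whose symbol has winding number $\nu\neq0$. All monopole configurations are included. For every sufficiently small gauge coupling, and uniformly in the volume, Wilson loops are shown to obey the perimeter law. Two distant loops factorize exponentially fast up to the phase $\exp(-2\pi i\Lk/k)$, where $\Lk$ is their linking number and $k=2\nu q^2$. Thus the induced Chern--Simons term removes Polyakov's confinement. The proof embeds the gauge field in $SU(2)$ and leads to a convergent tree expansion.
\end{abstract}

\tableofcontents

\section{Introduction}
The force between static charges in a lattice gauge theory is read off from the expectation $\<W_j\>$ of the parallel transport around a large loop $j$. Decay with the enclosed area signals confinement, and decay with the length $|j|_1$ signals its absence. In three Euclidean dimensions the compact $U(1)$ theory confines at every value of the coupling constant $g$. However rare the magnetic monopoles are, they form a plasma which disorders large loops. Massive fermions in a Chern insulator phase have long been expected to overturn this conclusion, because their determinant contains a Chern--Simons term. We prove that they do.

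Confinement by monopoles was discovered by Polyakov in \cite{Po} and proved for the Villain action by G\"opfert and Mack in \cite{GM}. The induced Chern--Simons term was found by Redlich in \cite{Re}. Its coefficient on the lattice was computed by Coste and L\"uscher in \cite{CL}, and is expressed as a winding number by Golterman, Jansen and Kaplan in \cite{GJK}. Pisarski (\cite{Pi}), Affleck, Harvey, Palla and Semenoff (\cite{AHPS}) and Fradkin and Schaposnik (\cite{FS}) argued that such a term suppresses isolated monopoles and so liberates electric charges. The parton theory of chiral spin liquids (\cite{WWZ}) rests on this prediction. Lattice models with a prescribed quadratic Chern--Simons action have been analyzed in \cite{FM}, \cite{JS}, \cite{XC}. To our knowledge the prediction has not been proved in a model with both dynamical fermions and unrestricted monopoles.

We consider fermions of charges $\pm q$ with winding number $\nu\ne0$ and put $k=2\nu q^2$. For all small $g$, uniformly in the volume, we aim to
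\begin{enumerate}[(1)]
\item prove the perimeter law $|\<W_j\>|\ge e^{-|j|_1}$, and to
\item prove that for loops $j,j'$ at distance $r$
$$\frac{\<W_jW_{j'}\>}{\<W_j\>\<W_{j'}\>}=\exp\Big(-\frac{2\pi i}{k}\Lk(j,j')+O\big(|j|_1|j'|_1e^{-cg^2r}\big)\Big).$$
\end{enumerate}
Both statements are contained in Theorem \ref{main}, our main result. They are specialized to Wilson fermions in Corollary \ref{wilson}. If $q\ge2$, the fermions cannot screen a unit charge, so (1) is a statement of deconfinement. The phase in (2) is the mutual statistics of the anyons of level $k$ Chern--Simons theory.

The weight of the model is complex, and no gauge makes the potential small around a monopole. Our strategy is to regard the two flavors as an $SU(2)$ doublet. Since $\pi_1(SU(2))=\pi_2(SU(2))=0$, there is an $SU(2)$ gauge in which the potential is of order $1/\ell$ outside the large field regions, whatever magnetic charge they enclose. Here $\ell$ is a block size. In this gauge the determinant can be expanded around the free propagator. The result is a Chern--Simons phase times local factors which differ from $1$ by $O(1/\ell)$ per block. Gauge invariance then forces every connected cluster of these factors to be magnetically neutral. What remains is a gas of polymers interacting through the massive Maxwell--Chern--Simons field, which we control by a tree expansion.

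Several ingredients are taken from earlier work. Interpolating a lattice gauge field cell by cell is an idea of L\"uscher (\cite{Lu}). The lattice Chern--Simons form is of the Villain type used in \cite{JS}. The tree bound is that of Procacci and Yuhjtman (\cite{PY}), in the complex version of Ueltschi (\cite{Ue}).

Let us note that the embedding requires an even number of flavors. We do not treat a single flavor or the continuum limit, and we do not optimize the range of $g$.

In Section \ref{s2} the model is defined. In Section \ref{s3} the determinant is written as a sum over neutral polymers. In Section \ref{s4} the gauge field is integrated out and the main theorem is proved. Section \ref{s5} deals with Wilson fermions. Three standard tools are proved in the Appendices.

\section{The lattice gauge theory}\label{s2}
In this section we define the model and its observables, and introduce the lattice Chern--Simons form.

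\subsection{The model}
We work on the cubic complex with vertex set $(\Z/L\Z)^3$. Edges are denoted by $b$ and plaquettes by $p$. We write $d$ for the coboundary, $d^*$ for its adjoint, $\<\cdot,\cdot\>$ for the bilinear pairing of cochains, and $|\cdot|_1,|\cdot|_2,|\cdot|_\infty$ for the usual norms.

Fix complex square matrices $T_0,T_{\pm1},T_{\pm2},T_{\pm3}$. For invertible matrices $U_b$ acting on a separate index, set
$$(D(U)\psi)(x):=T_0\psi(x)+\sum_{r=1}^3\big(T_rU_{(x,x+e_r)}\psi(x+e_r)+T_{-r}U_{(x-e_r,x)}^{-1}\psi(x-e_r)\big).$$
We assume that the symbol $\hat D(\xi)=T_0+\sum_r(T_re^{i\xi_r}+T_{-r}e^{-i\xi_r})$ is invertible for all $\xi\in\R^3$ and that the integer
$$\nu:=-\frac1{24\pi^2}\int_{[0,2\pi]^3}\tr(\hat D^{-1}d\hat D)^3$$
is not zero. We fix an integer $q\ge1$ and set $k:=2\nu q^2$.

A gauge field consists of angles $\theta_b\in[0,2\pi)$ and integers $n_p$. Its field strength is $F:=d\theta+2\pi n$ and its monopole charge is $m:=dn$.

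\subsection{The Wilson loops}
For an integer $1$-cochain $j$ we define
$$Z(j):=\sum_n\int d\theta\,e^{-|F|_2^2/(2g^2)}\det D(e^{iq\theta})\det D(e^{-iq\theta})\,e^{i\<j,\theta\>},$$
and $\<W_j\>:=Z(j)/Z(0)$, $\<W_jW_{j'}\>:=Z(j+j')/Z(0)$. By a \emph{loop} we mean a sum of at most $g^{-1/4}$ boundaries of oriented lattice rectangles. The rectangles may have any size, from one plaquette upwards.

The constants $C,c>0$ depend only on the matrices $T_r$ and on $q$, unless indicated otherwise. We always assume that $g$ is small and that $L$ is large depending on $g$.

\subsection{The Chern--Simons form}
Let $\cup$ be the cubical cup product. For a real $1$-cochain $A$ and an integer $2$-cochain $n$, put
$$\cs(A,n):=\sum\big(A\cup(dA+2\pi n)+2\pi n\cup A\big),$$
where the sum is over all cubes. Define $S$ from $2$-cochains to $1$-cochains by $\<A,Sn\>=\frac12\sum(A\cup n+n\cup A)$. Thus $(Sn)_b$ is the mean of $n$ over the two plaquettes normal to $b$ whose centers are displaced from that of $b$ by $\pm(\frac12,\frac12,\frac12)$. The Leibniz rule gives, for every integer $1$-cochain $y$ and real $0$-cochain $\lambda$,
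\begin{align}
&\cs(A,n)=\<A,SdA\>+4\pi\<A,Sn\>,\label{cs0}\\
&\cs(A+2\pi y,n-dy)-\cs(A,n)\in4\pi^2\Z,\label{cs1}\\
&\cs(A+d\lambda,n)-\cs(A,n)=-2\pi\sum(\lambda\cup dn+dn\cup\lambda).\label{cs2}
\end{align}
Since $k$ is even, $e^{ik\cs/4\pi}$ is invariant under the change in \eqref{cs1}.

Let $j,j'$ be loops at distance at least $2$, and write $j'=d^*I'$ with an integer $2$-cochain $I'$. Then $\Lk(j,j'):=\<S^*j,I'\>$ is the signed number of crossings of $j$ through the surface $I'$, that is, the linking number.

\section{Polymer formulation of the determinant}\label{s3}
In this section we extract the Chern--Simons phase from the determinant and expand the remainder in polymers.

\subsection{Blocks and labels}
Set
$$\delta:=g^{1/2},\qquad \ell:=\lfloor g^{-1/12}\rfloor,\qquad\alpha:=143/144,$$
so that $\delta\le\ell^{-6}$. Let $L$ be a multiple of $\ell$. The \emph{coarse complex} has spacing $\ell$, and its closed cubes $Q$ are called \emph{blocks}. For a union $Y$ of blocks, $|Y|$ is their number and $Y^+$ is the union of the blocks meeting $Y$. The operator $R$ sums a cochain over the unit cells of a coarse cell, so that $dR=Rd$.

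A \emph{term} is a function
$$f(\theta,F)=\int e^{i\<j,\theta\>+i\<J,F\>}d\varrho(j,J),$$
given together with a complex measure $\varrho$ on integer $1$-cochains $j$ and complex $2$-cochains $J$. Its norm is
$$\|f\|:=\int e^{4s(j,J)}d|\varrho|,\qquad s(j,J):=\frac1\ell\sum_b|j_b|^\alpha+\sum_p|\delta\re J_p|^\alpha .$$
This norm is submultiplicative because $s$ is subadditive. We write $\sharp J$ for the number of plaquettes with $\im J_p\ne0$.

All cutoff functions are taken in a fixed Gevrey class of order $1/\alpha'$, where $\alpha<\alpha'<1$. Choose $\chi$ supported in $[-\frac34,\frac34]$ with $\sum_{z\in\Z}\chi(\cdot-z)=1$. Choose a partition of unity $\chi_0,\dots,\chi_{19}$ on $\R/2\pi\Z$ with $\chi_v$ supported within $\pi/10$ of $\pi v/10$. We insert
\begin{equation}\label{win}
1=\sum_{z,v}\prod_p\chi(F_p/\delta-z_p)\prod_B\chi_{v_B}(q(R\theta)_B),
\end{equation}
where $B$ runs over the coarse edges. We call $z,v$ the \emph{labels} and the factors the \emph{windows}. Integration by parts gives $|\hat\chi(\xi)|\le Ce^{3|\im\xi|/4-c|\xi|^{\alpha'}}$ for $\xi\in\C$. For $z\ne0$ we shift the contour of Fourier inversion by $\delta/g$. This represents the window as a term with
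\begin{equation}\label{large}
|\im J_p|=1/g,\qquad\|\chi(F_p/\delta-z)\|\le C\exp(-|z|g^{-1/2}/4).
\end{equation}
In all other terms $J$ will be real.

Fix the labels. Until Proposition \ref{poly}, identities involving $(\theta,F)$ are meant on the support of the windows. There $F_p=\delta z_p+u_p$ with a term $u_p$ of norm at most $C\delta$. The representative $\Theta_B$ of $q(R\theta)_B$ near $\pi v_B/10$ is a term with $J=0$ and norm at most $C$. Put
$$\Phi:=qRF,\qquad N:=(\Phi-d\Theta)/2\pi.$$
Then $N$ is an integer cochain and $dN=qRm$. The values of $N$ and $m$ on a cell are determined by the labels on that cell, since the labels give these integers with an error less than $1/2$. Labels whose windows vanish identically on some block do not contribute, and a term involving such a block is defined to be zero.

A block is \emph{bad} if it contains a plaquette with $z_p\ne0$. It is \emph{irregular} if it meets a bad block, and \emph{regular} otherwise. On a block which is not bad, $m=0$ and $|N|\le3$.

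Every term below has a \emph{core} $Y$, which is a connected union of blocks. The term depends on $\theta,F,v$ only in $Y$, and on $z$ only in $Y^+$. Norms are bounded uniformly in the labels unless these are displayed.

\subsection{The auxiliary $SU(2)$ connection}
We use forms which are smooth on each closed coarse cell and have matching pullbacks to common faces. Let $W$ be the cubical Whitney map from coarse cochains to such forms. It commutes with $d$ and is a right inverse of integration over cells. For a map $\varphi$ into the sphere of traceless Hermitian $2\times2$ matrices with $\varphi^2=1$, define $\Omega$ by $d\varphi\wedge d\varphi=4i\varphi\Omega$. Thus $\Omega$ is half the pullback of the area form.

For an arbitrary integer coarse $2$-cochain $N$ we construct $\varphi$ and a real $1$-form $\zeta$ with
$$d\zeta=2\pi WN-\Omega$$
on the $2$-skeleton and on all blocks with $dN=0$.
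\begin{itemize}
\item On edges take $\varphi=\sigma_3$ and $\zeta=0$.
\item On a face take $\varphi$ equal to $\sigma_3$ near the boundary and of degree $N$. Then $2\pi WN-\Omega$ has integral zero, so it has a primitive whose pullback to the boundary vanishes.
\item On the boundary of a block with $dN=0$ the map $\varphi$ has degree zero, so it extends inside. Any primitive of $2\pi WN-\Omega$ differs from $\zeta$ on the boundary sphere by an exact form, so $\zeta$ extends as well.
\end{itemize}
We make these choices translation invariant and dependent only on the values of $N$ on the cell.

Put $\omega:=W\Theta+\zeta$ and $\A':=\frac12\varphi\,d\varphi+i\varphi\omega$. From $\varphi\,d\varphi=-d\varphi\,\varphi$ we obtain
\begin{equation}\label{curv}
d\varphi+[\A',\varphi]=0,\qquad d\A'+\A'\wedge\A'=i\varphi(\Omega+d\omega)=i\varphi W\Phi .
\end{equation}
Define $\CS(\B):=-\frac1{4\pi}\int\tr(\B\wedge d\B+\frac23\B^3)$. The density of $\CS(\frac12\varphi\,d\varphi)$ vanishes, being a $3$-form pulled back from a $2$-sphere. Hence the density of $\CS(\A')$ is
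\begin{equation}\label{dens}
\frac{\omega\wedge(d\omega+2\Omega)}{2\pi}=\frac{W\Theta\wedge W\Phi+2\pi WN\wedge W\Theta+\zeta\wedge(d\zeta+2\Omega)+d(W\Theta\wedge\zeta)}{2\pi}.
\end{equation}
With the bilinear forms $h'_Q$ of Lemma \ref{hom}, set
$$\beta(N):=\sum_Q\beta_Q(N),\qquad\beta_Q(N):=\frac1{2\pi}\int_Q\zeta\wedge(d\zeta+2\Omega)-2\pi h'_Q(N,N),$$
where the integral is omitted if $dN(Q)\ne0$. The real number $\beta_Q(N)$ depends only on the values of $N$ on $Q$.

\begin{lemma}\label{hopf}
Let $y$ be an integer coarse $1$-cochain. Then $e^{i\beta(dy)}=1$. If $y$ vanishes on every block with $dN\ne0$, then $e^{i\beta(N+dy)}=e^{i\beta(N)}$.
\end{lemma}
\begin{proof}
Apply \eqref{dens} and \eqref{h2} with $N=dy$, $\Theta=-2\pi y$ and $\Phi=0$. Then $d\omega=-\Omega$ and
$$\frac1{2\pi}\int\omega\wedge\Omega=\frac1{2\pi}\cs(\Theta,N)+\beta(N).$$
The first term on the right lies in $2\pi\Z$ by \eqref{cs1}. Since $\Omega$ is exact and the cohomology of the torus is torsion free, $\varphi$ lifts through the Hopf fibration to a map into $S^3$. The integral on the left does not depend on the choice of the primitive $\omega$. We may therefore compute it with the pullback of the contact form of $S^3$, and it equals $\pm4\pi^2$ times the degree of the lift. This proves the first claim.

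For the second claim we may assume that $y$ is supported on one edge. Only the four blocks around this edge contribute to $\beta(N+dy)-\beta(N)$. On their union $N$ is closed, so there it equals $dy_0$ for an integer cochain $y_0$, which we extend by zero. The difference is then $\beta(dy_0+dy)-\beta(dy_0)\in2\pi\Z$.
\end{proof}

We return to the cochain $N$ given by the labels. Let $\eta$ be the Whitney interpolation of the function which is $0$ on the vertices of bad blocks and $1$ on the other coarse vertices. Then $\A:=\eta\A'$ is defined on the whole torus and equals $\A'$ on regular blocks.

To make the forms globally smooth, we pull them back by a map which acts on each coordinate as $x\mapsto\ell\vartheta(x/\ell)$. Here $\vartheta$ is smooth and nondecreasing, $\vartheta(x+1)=\vartheta(x)+1$, and $\vartheta=0$ near $0$. This changes no integral over a coarse cell, and we keep the same letters. Only finitely many pairs $(\varphi,\zeta)$ occur on blocks which are not bad. Therefore
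\begin{equation}\label{smooth}
\|\nabla^r\A(x)\|\le C\ell^{-1-r}\qquad(r=0,1,2).
\end{equation}

\begin{lemma}\label{phase}
There are terms $f_Q,E_Q$ with core $Q$ such that
$$e^{i\nu\CS(\A)}=e^{ik\cs(\theta,n)/4\pi}\,e^{i\nu\beta(N)}\prod_{Q\ \mathrm{regular}}e^{f_Q}\prod_{Q\ \mathrm{irregular}}E_Q,$$
with $\|f_Q\|\le C\ell^4\delta^2$ and $\|E_Q\|\le\exp\big(C\ell^3(1+\sum_{p\subset Q}|z_p|)\big)$.
\end{lemma}
\begin{proof}
Integrate \eqref{dens} over the regular blocks. The result is that $\CS(\A)$ equals
$$\frac1{2\pi}\int(W\Theta\wedge W\Phi+2\pi WN\wedge W\Theta)+\beta(N)+2\pi h'(N,N)$$
plus one correction for each irregular block. The boundary integrals of $W\Theta\wedge\zeta$ are included in these corrections. Each correction is a real polynomial of degree at most three in the variables $\Theta_B$ of the block, with nonconstant coefficients bounded by $C(1+|N|)$.

Now apply \eqref{h2}, then \eqref{cs1} to replace $(\Theta,N)$ by $(qR\theta,qRn)$, and then \eqref{h1}. Modulo $2\pi$, the displayed expression becomes
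\begin{align*}
&\frac{q^2}{2\pi}\cs(\theta,n)+\beta(N)+\frac{q^2h(F,F)+h'(\Phi,\Phi)}{2\pi}\\
&\qquad+q^2\big(h(m,\theta)-h(\theta,m)\big)+h'(dN,\Theta)-h'(\Theta,dN).
\end{align*}
On a regular block only the quadratic forms in $F=u$ remain, and they give $f_Q$. On an irregular block we substitute $F=\delta z+u$. Real constants give factors of modulus one. The exponential of $i\nu q^2(h_Q(m,\theta)-h_Q(\theta,m))$ is a character $e^{i\<j,\theta\>}$ with $|j|_1\le C\ell^4\sum_{p\subset Q}|z_p|$. The other factors are bounded by $\|e^f\|\le e^{\|f\|}$.
\end{proof}

\subsection{The derivative expansion}
\begin{lemma}\label{det}
The following equality holds.
$$\frac{\det D(e^{iq\theta})\det D(e^{-iq\theta})}{\det D(1)^2}=e^{i\nu\CS(\A)}\exp\Big(\sum_Y(f^0_Y+f^1_Y)\Big)\det\Big(1+\sum_YK_Y\Big).$$
Here $f_Y^0,f_Y^1$ and the entries of $K_Y$ are terms with core $Y$, and $f_Y^0$ has $J=0$. The matrices $K_Y$ are indexed by the sites of the irregular blocks and the internal indices, and $K_Y(x,x')=0$ unless $x,x'\in Y$. For every fixed $\kappa>0$ and small $g$,
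$$\sum_{Y\supset Q}e^{\kappa|Y|}\|f^0_Y\|\le\frac{C_\kappa}\ell,\quad\sum_{Y\supset Q}e^{\kappa|Y|}\|f^1_Y\|\le C_\kappa\ell\delta,\quad\sum_{Y,x'}e^{\kappa|Y|}\|K_Y(x,x')\|\le C_\kappa .$$
\end{lemma}
\begin{proof}
\emph{Change of gauge.} Assign a site $x$ and the edges $(x,x+e_r)$ to the half-open block containing $x$, and let $o(x)$ be its lowest corner. Let $\Gamma_x$ be the path from $o(x)$ to $x$ which follows the directions $1,2,3$ in this order. Let $H(\Gamma)$ be the ordered exponential of $\A$ along $\Gamma$, with $H(\Gamma\Gamma')=H(\Gamma)H(\Gamma')$. For $b=(x,x')$ put
$$\Lambda_x:=e^{-iq\theta(\Gamma_x)\sigma_3}H(\Gamma_x),\qquad U_b:=\Lambda_x^{-1}e^{iq\theta_b\sigma_3}\Lambda_{x'} .$$
The product of the two determinants is $\det D(U)$, and $\|U_b^{\pm1}\|\le C$.

Suppose that $b$ is assigned to $Q$. The closed path $\Gamma_x\,b\,\Gamma_{x'}^{-1}[o(x'),o(x)]$ bounds a surface $\Sigma_b\subset Q$. This surface has at most $C\ell$ plaquettes if $o(x)=o(x')$, and at most $C\ell^2$ otherwise. If $Q$ is regular, \eqref{curv} and Stokes' theorem give
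$$U_b=e^{i\epsilon_b\varphi(x)}H(b),\qquad\epsilon_b:=qu(\Sigma_b)-\int_{\Sigma_b}W(qRu).$$
Moreover,
\begin{equation}\label{eps}
\|\epsilon_b\|\le C\ell^2\delta,\qquad\sum_{b\text{ assigned to }Q}\|\epsilon_b\|\le C\ell^4\delta .
\end{equation}
Let $U'_b:=U_b$ for edges assigned to regular blocks, and $U'_b:=H(b)$ otherwise. Then $\|(U'_b)^{\pm1}-1\|\le C/\ell$ for every edge.

\emph{Expansion in chains.} The kernel of $D(1)^{-1}$ is the periodization of an exponentially decaying kernel on $\Z^3$, because $\hat D^{-1}$ is analytic in a strip. Hence $D(U')^{-1}$ and
$$\cS(U'):=\tr\log\big(1+D(1)^{-1}(D(U')-D(1))\big)$$
have convergent Neumann series, which are sums over chains of free propagators. Let the length $t$ of a chain be the sum of the lengths of its steps in $\Z^3$ and its number of vertices. The series remain convergent in norm with the weight $e^{ct}$. A chain has a core of at most $C(1+t/\ell)$ blocks, so this weight absorbs $e^{\kappa|Y|}$ for large $\ell$.

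The difference $D(U)-D(U')$ has entries only between sites of irregular blocks. Restricting $D(U')^{-1}(D(U)-D(U'))$ to these sites gives $\sum_YK_Y$ and its bound. It remains to expand $\cS(U')$.

\emph{The current.} Define traceless matrices $\cJ_b$ by $\dot\cS=\sum_b\tr(\cJ_b\dot U_bU_b^{-1})$. Suppose that the links are the ordered exponentials of a connection $\B$ which obeys \eqref{smooth} and has curvature $\F$. We claim that
\begin{equation}\label{cur}
\cJ_{(x,x+e_1)}=-\frac{i\nu}{2\pi}\F_{23}(x)+O(\ell^{-3}),
\end{equation}
and cyclically. The remainder is a sum of terms whose norms, weighted by $e^{\kappa|Y|}$, add up to at most $C_\kappa\ell^{-3}$.

In chains of length at most $\ell$ we apply Taylor's formula at $x$, counting $\B$ and each derivative as of order one. The remainders after order two are $O(\ell^{-3})$ and have cores of bounded size. The longer chains, which include those winding around the torus, contribute $O(e^{-c\ell})$. So do their Taylor polynomials. Thus the leading part of $\cJ_b$ is the Taylor polynomial computed on $\Z^3$. It is a universal polynomial of order at most two in $\B(x)$ and $\nabla\B(x)$.

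On $\Z^3$ the matrix $\cJ_b$ is gauge covariant. By dilating a fixed smooth connection and gauge transformation, we see that the polynomial is covariant too. In the radial gauge at $x$ we have $\B(x)=0$ and $\partial_r\B_{r'}(x)=\frac12\F_{rr'}(x)$. The polynomial is therefore linear in $\F(x)$, with scalar coefficients by $SU(2)$ invariance.

To find the coefficients, take $\B$ constant, so that $\F_{rr'}=[\B_r,\B_{r'}]$. For elements of $su(2)$ the trace $\tr(\B_r\B_{r'}\B_{r''})$ is totally antisymmetric. Hence only three first order vertices contribute to the cubic part of $\cS$ per site, which equals
$$\frac{(-i)^3}{3(2\pi)^3}\int\tr(\hat D^{-1}d\hat D)^3\cdot\tr(\B_1\B_2\B_3)=-\frac{i\nu}{2\pi}\tr(\B_1[\B_2,\B_3]).$$
Differentiation in $\B_1$ proves \eqref{cur}.

\emph{Conclusion.} Apply \eqref{cur} to $\B=t\A$ and integrate over $t\in[0,1]$. Here $\dot U_bU_b^{-1}=\A_r(x)+O(\ell^{-2})$ for $b=(x,x+e_r)$. Replacing the sum over $x$ by an integral costs $O(\ell^{-4})$ per site. We obtain $\cS(H)=i\nu\CS(\A)+\sum_Yf^0_Y$, with an error $O(\ell^{-4})$ per site and thus $O(1/\ell)$ per block.

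Finally let $\sum_Yf^1_Y:=\cS(U')-\cS(H)$. Its part linear in $\epsilon$ is $\sum_bi\epsilon_b\tr(\cJ_b\varphi)$. On regular blocks the curvature is $i\varphi W(qRu)$, of norm $O(\delta)$. By \eqref{eps} and \eqref{cur} the linear part is at most $C_\kappa\ell^4\delta(\delta+\ell^{-3})$ per block. The higher orders are at most $C_\kappa\ell^3(\ell^2\delta)^2$ per block. Both are $O(\ell\delta)$, because $\delta\le\ell^{-6}$.
\end{proof}

\subsection{Neutral polymers}
A \emph{polymer} is a tuple $\gamma=(X,m_\gamma,N_\gamma,j_\gamma,J_\gamma)$. Here $X$ is a connected union of blocks which supports the other four entries. The integer $3$-cochain $m_\gamma$ has total charge zero, and $N_\gamma$ is an integer coarse $2$-cochain with $dN_\gamma=qRm_\gamma$. The pair $(j_\gamma,J_\gamma)$ is as in a term, with $|\im J_{\gamma,p}|\in\{0,1/g\}$.

\begin{proposition}\label{poly}
There is a complex measure $\varrho$ on polymers such that, for every sum $j$ of loops,
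\begin{align*}
\frac{Z(j)}{\det D(1)^2}={}&\sum_{M\ge0}\frac1{M!}\int_{X_1,\dots,X_M\ \mathrm{disjoint}}\prod_{a=1}^Md\varrho(\gamma_a)\sum_{n:\,dn=\sum m_{\gamma_a}}e^{i\nu\beta(qRn-\sum N_{\gamma_a})}\\
&\cdot\int d\theta\,\exp\Big(-\frac{|F|_2^2}{2g^2}+\frac{ik}{4\pi}\cs(\theta,n)+i\<j+\textstyle\sum j_{\gamma_a},\theta\>+i\<\textstyle\sum J_{\gamma_a},F\>\Big).
\end{align*}
For every block $Q$,
\begin{equation}\label{act}
\int_{X\supset Q}e^{10|X|+5\sharp J_\gamma+4s(j_\gamma,J_\gamma)}d|\varrho|\le C/\ell .
\end{equation}
The bound improves to $C\ell\delta$ on $\{J_\gamma\ne0\}$ and to $\exp(-g^{-1/3})$ on $\{\sharp J_\gamma\ne0\}$. If $m_\gamma\ne0$, then $\sharp J_\gamma\ne0$.
\end{proposition}
\begin{proof}
Insert \eqref{win} and apply Lemmas \ref{phase} and \ref{det}. Absorb $f_Q$ into $f^1_Q$. Expand each $e^{f_Y^0}$ and $e^{f_Y^1}$ as $1+(e^f-1)$. Expand $\det(1+\sum K_Y)$ in families of disjoint cycles, choosing one $Y$ for each matrix entry. The core of a cycle is the union of these $Y$.

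Fix $z$ and a resulting family of factors, which always includes the $E_Q$. Decompose the union of the sets $Y^+$ into components connected through faces, and call them \emph{clusters}. Cores in different clusters are disjoint, and every monopole lies in a core.

\emph{Neutrality.} Let $\mathcal Y$ be the union of the cores in one cluster. The change of variables $\theta\mapsto\theta+\lambda\,d1_{\mathcal Y}$ $(\lambda\in\R)$, followed by reduction modulo $2\pi$ at fixed $F$, preserves the integration measure. It also preserves $F$, the Wilson loops, and the angles $\theta$ in every core.

By Lemma \ref{hopf}, $e^{i\nu\beta(N)}$ does not depend on the representatives $\Theta_B$ chosen outside the cores. The labels $v_B$ there can therefore be summed out. After the change of variables we may use the representatives $\Theta+q\lambda Rd1_{\mathcal Y}$, which give the same $N$. Thus only $e^{ik\cs/4\pi}$ changes. By \eqref{cs2} it is multiplied by $e^{-ik\lambda m(\mathcal Y)}$, where $m(\mathcal Y)$ is the total charge in the cluster. Since $k\neq0$ and $\lambda$ is arbitrary, the family contributes zero unless every cluster is neutral.

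\emph{Factorization.} For a neutral cluster $X'$, choose an integer cochain $N_{X'}$ on its interior faces with $dN_{X'}=qRm$ in $X'$. The choice depends only on $X'$ and on $m$ in $X'$. Lemma \ref{hopf} gives
$$e^{i\nu\beta(N)}=e^{i\nu\beta(qRn-\sum N_{X'})}\prod_{X'}\exp\Big(i\nu\sum_{Q\subset X'}\big(\beta_Q(N)-\beta_Q(N-N_{X'})\big)\Big).$$
Each factor in the product is a phase determined by the labels in $X'$.

We now keep explicitly the constraint that $dn$ has the value given by $z$. At each plaquette with $z_p=0$ we expand the window as
$$\chi(F_p/\delta)=1-\sum_{z'\ne0}\chi(F_p/\delta-z').$$
Each new factor is given a block containing $p$ as its core. Let $X_1,\dots,X_M$ be the connected components of the union of all the sets $Y^+$. Outside these sets the labels $v$ sum to $1$, and the remaining sums factorize over the components. Collecting them, with $N_\gamma:=\sum_{X'\subset X}N_{X'}$, defines $\varrho$.

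\emph{Bounds.} Fix $X$. Since $|X|\le27\sum|Y|$, the weights $e^{\kappa|Y|}$ provide a factor $e^{-\kappa|X|/27}$. The sum over $v$ with its windows costs $C^{|X|}$, with $C$ independent of $\kappa$.

A plaquette with $z_p\ne0$ makes a bounded number of blocks irregular. Their factors $E_Q$ and the sum over cycles cost at most $\exp(C_\kappa\ell^3|z_p|)$, because the sum over cycles is bounded by the product over rows of one plus the row sum. By \eqref{large}, all nonzero choices of $z_p$ or $z'$ at one plaquette together have weight at most $\exp(-g^{-1/2}/8)$, including the factor $e^5$.

The family of factors is not empty. The mass of the polymers with given $X$, weighted by $e^{5\sharp J+4s}$, is therefore at most
$$C^{|X|}e^{-\kappa|X|/27}\Big(\exp\big(C_\kappa|X|(\ell^{-1}+\ell\delta+\ell^3e^{-g^{-1/2}/8})\big)-1\Big).$$
There are at most $C^t$ sets $X\supset Q$ with $|X|=t$, so a large fixed $\kappa$ gives \eqref{act}. If $J_\gamma\ne0$, a factor counted by the second or third summand must occur. If $\sharp J_\gamma\ne0$, one counted by the third must occur. This gives the improved bounds. Finally, a monopole requires a plaquette with $z_p\neq0$.
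\end{proof}

\section{Upper bound on the cluster expansion}\label{s4}
In this section we integrate out the gauge field and bound the Mayer series of the resulting gas.

\subsection{The Gaussian integral}
Put $\mu:=kg^2/2\pi$. We take Fourier transforms at the centers of the cells and write $\hat\xi_r=2\sin(\xi_r/2)$. Between $1$- and $2$-cochains both $d$ and $d^*$ become the Hermitian matrix $\mathsf c=i\hat\xi\times$, and $S$ becomes the scalar $\hat S=\cos((\xi_1+\xi_2+\xi_3)/2)$. Let $G$ be the convolution with symbol $(|\hat\xi|^2+\mu^2\hat S^2)^{-1}$. Then $G\ge1/13$. On $(\ker d)^\perp$ the operator $\mathsf M:=d^*d-i\mu Sd$ has the inverse
\begin{equation}\label{inv}
\mathsf M^{-1}=G(1+i\mu\hat S\mathsf c^{-1}).
\end{equation}

In Proposition \ref{poly}, choose one representative $n$ in each class modulo exact integer cochains. By \eqref{cs1}, the sum over the class unfolds $\theta$ to a real cochain $A$, taken modulo $2\pi$ times the closed integer cochains. Let $j,J$ denote the total sources. By \eqref{cs0}, the integral over the compact directions $\ker d$ vanishes unless the integer cochain $j+kSn$ satisfies
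\begin{equation}\label{sel}
j+kSn\perp\ker d .
\end{equation}
In that case the integral is a nonzero constant, independent of $(j,J,n)$, times
\begin{equation}\label{gauss}
\begin{split}
&\cG(j,J,n):=\exp\Big(\frac{g^2}2\<\tau,\mathsf M^{-1}\tau\>-\frac{2\pi^2}{g^2}|n|_2^2+2\pi i\<J,n\>\Big),\\
&\tau:=i(j+kSn+d^*J)-\frac{2\pi}{g^2}d^*n .
\end{split}
\end{equation}

Call a polymer \emph{small} if $|X|<L/(4\ell)$, and let its \emph{box} be the smallest box of blocks containing $X$. For a small polymer choose an integer $n_\gamma$ in the interior of the box with $dn_\gamma=m_\gamma$ and $|n_\gamma|_1\le C\ell|X||m_\gamma|_1$.

By \eqref{cs2}, $d^*Sn$ is supported on corners of monopole cubes. Since the polymers are disjoint, \eqref{sel} forces $d^*(j_\gamma+kSn_\gamma)=0$ for each small polymer separately, and we discard those which violate this. The contraction of Appendix \ref{apA} then gives an integer $I_\gamma$ in the box with
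\begin{equation}\label{fill}
d^*I_\gamma=j_\gamma+kSn_\gamma,\qquad\sum_p|I_{\gamma,p}|^\alpha\le C\ell|X|\sum_b|(j_\gamma+kSn_\gamma)_b|^\alpha .
\end{equation}

For given $dn$, testing \eqref{sel} on constant cochains fixes the three remaining integer fluxes of $n$. So at most one class $n$ contributes. If all polymers are small, this is the class of $\sum n_\gamma$. The phase involving $\beta$ is then $1$ by Lemma \ref{hopf}, because $qRn_\gamma-N_\gamma$ is closed and supported in a box, and hence exact.

If some polymers are not small, we merge all of them into one \emph{large particle} by adding their data. Its cochain $n_\gamma$ is any solution of \eqref{sel} for these data with $dn_\gamma=m_\gamma$, and the particle is discarded if there is none. The phase involving $\beta$ depends only on this particle, and we absorb it into $\varrho$. By \eqref{act}, the total mass of the large particles, weighted by $e^{9|X|+5\sharp J+4s}$, is at most $CL^3e^{-L/(4\ell)}$.

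From now on a \emph{particle} is a small polymer or a large particle. We also associate with a loop $j$ the data $(j,0,0)$ and the union $X$ of the blocks it meets. The exponent in \eqref{gauss} is quadratic. Let $-u(\gamma,\gamma')$ be its cross term, except that $u:=+\infty$ for two particles which intersect or are both large. We have shown that $Z(j)$ is a nonzero constant times $\cG(j)\Xi(j)$, where
$$\Xi(j):=\sum_{M\ge0}\frac1{M!}\int\prod_{a=1}^M\cG(\gamma_a)e^{-u(j,\gamma_a)}d\varrho(\gamma_a)\prod_{a<a'}e^{-u(\gamma_a,\gamma_{a'})}.$$

\begin{lemma}\label{lemG}
\begin{enumerate}[(i)]
\item With $\tilde\jmath:=j+d^*\re J-\mu S\im J$ and $\tilde m:=2\pi dn+g^2d\im J$,
$$\log|\cG(j,J,n)|=\frac{g^2}2|\im J|_2^2-\frac1{2g^2}\<\tilde m,G\tilde m\>-\frac{g^2}2\<\tilde\jmath,G\tilde\jmath\>.$$
\item Let $\gamma$ be a particle or a loop, and let $\gamma'$ be a small polymer whose box does not meet $X$. Then $-u(\gamma,\gamma')=\<\bar F_\gamma,\Psi_{\gamma'}\>$ modulo $2\pi i$, where
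\begin{align*}
\bar F_\gamma&:=G\big(2\pi d^*m_\gamma+ig^2(d+i\mu S^*)(j_\gamma+d^*J_\gamma)\big),\\
\Psi_{\gamma'}&:=i(J_{\gamma'}+I_{\gamma'})-2\pi n_{\gamma'}/g^2 .
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $\tilde n:=2\pi n+g^2\im J$ and $\hat\jmath:=j+kSn+d^*\re J$, so that $\tau=i\hat\jmath-d^*\tilde n/g^2$. By \eqref{inv},
$$\log|\cG|=\frac{g^2}2|\im J|_2^2-\frac{\<\tilde n,(1-\mathsf c^2G)\tilde n\>}{2g^2}-\frac{g^2}2\<\hat\jmath,G\hat\jmath\>+\mu\<S\tilde n,G\hat\jmath\>.$$
Now use $1-\mathsf c^2G=(d^*d+\mu^2S^*S)G$ on $2$-cochains, and $\hat\jmath-\mu S\tilde n/g^2=\tilde\jmath$.

(ii) Let $\bar F:=g^2d\mathsf M^{-1}\tau_\gamma+2\pi n_\gamma$. This field solves
$$(d^*-i\mu S)\bar F=ig^2(j_\gamma+d^*J_\gamma),\qquad d\bar F=2\pi m_\gamma .$$
Apply $d+i\mu S^*$ to the first equation and $d^*$ to the second. Adding the results gives $\bar F=\bar F_\gamma$. Since $\tau_{\gamma'}=d^*\Psi_{\gamma'}$, the cross term in \eqref{gauss} is
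$$\<\bar F_\gamma,\Psi_{\gamma'}\>-2\pi i\<n_\gamma,I_{\gamma'}\>+2\pi i\<J_\gamma,n_{\gamma'}\>.$$
The second term lies in $2\pi i\Z$, and the third vanishes because the supports are disjoint.
\end{proof}

\subsection{Evaluation of upper bounds}
Lemma \ref{lemG}(i) and $G\ge1/13$ give the stability bound
\begin{equation}\label{stab}
\begin{split}
&\Big|\prod_a\cG(\gamma_a)\prod_{a<a'}e^{-u(\gamma_a,\gamma_{a'})}\Big|\le\prod_aw_0(\gamma_a),\\
&w_0(\gamma):=\exp\Big(\sharp J_\gamma-\frac{|m_\gamma|_2^2}{2g^2}-\frac{g^2}{26}|\tilde\jmath_\gamma|_2^2\Big).
\end{split}
\end{equation}
For a loop $j$, Lemma \ref{green} gives $|Gj|_\infty\le Cg^{-1/4}\log(1/g)\le g^{-1/2}$. Also $\re u(j,\gamma)=g^2\<\tilde\jmath_\gamma,Gj\>$ by Lemma \ref{lemG}(i). The cochain $\tilde\jmath_\gamma$ is supported on at most $C\ell^3|X|$ edges, and $2g^{3/2}x-g^2x^2/26\le26g$ for all real $x$. Hence for any two loops $j,j'$
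\begin{equation}\label{ext}
\begin{split}
&w_0(\gamma)\max(1,|e^{-u(j,\gamma)}|)\max(1,|e^{-u(j',\gamma)}|)\le w(\gamma),\\
&w(\gamma):=\exp\Big(|X|+\sharp J_\gamma-\frac{|m_\gamma|_2^2}{2g^2}\Big).
\end{split}
\end{equation}
Let $\psi$ be the function of Lemma \ref{tree} and $c_0>0$ a small constant. Set
\begin{align*}
a(\gamma)&:=|X|+s(j_\gamma,J_\gamma)+\sharp J_\gamma+|m_\gamma|_2^2/(8g^2),\\
\bar\psi(\gamma,\gamma')&:=\psi(u(\gamma,\gamma'))\,e^{c_0g^2\dist(X,X')}.
\end{align*}

\begin{lemma}\label{KP}
For every particle or loop $\gamma$,
$$\int\bar\psi(\gamma,\gamma')\,w(\gamma')e^{3a(\gamma')}d|\varrho|(\gamma')\le C\ell^{-1/2}a(\gamma).$$
For every loop $j$ we also have $\bar\psi(j,\gamma')\le C_g|j|_1e^{a(\gamma')}$.
\end{lemma}
\begin{proof}
Suppose that $\gamma'$ is large or that its box meets $X$. Then $\dist(X,X')\le C\ell|X'|$, so $\bar\psi\le2e^{|X'|}$. By \eqref{act} and the bound on large particles, these $\gamma'$ contribute at most $C|X|/\ell$.

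For the other $\gamma'$ we use Lemma \ref{lemG}(ii) and $\min(2,x)\le2x^\alpha$ to get
\begin{equation}\label{bond}
\bar\psi(\gamma,\gamma')\le2e^{|X'|/2}\Big(\sum_p|\Psi_{\gamma',p}|^\alpha\Big)\sum_{Q\subset\mathrm{box}(\gamma')}e^{c_0g^2\dist(X,Q)}\max_{p\subset Q}|\bar F_{\gamma,p}|^\alpha .
\end{equation}
By \eqref{fill},
$$\sum_p|\Psi_{\gamma',p}|^\alpha\le C\big(\ell^2|X'|+\delta^{-\alpha}1_{J_{\gamma'}\ne0}\big)s(j_{\gamma'},J_{\gamma'})+Cg^{-3}|X'|^2\big(\sharp J_{\gamma'}+|m_{\gamma'}|_1\big).$$
The three bounds of Proposition \ref{poly} therefore give, for each block $Q$,
\begin{equation}\label{child}
\int_{\mathrm{box}(\gamma')\supset Q}e^{|X'|}w(\gamma')e^{3a(\gamma')}\sum_p|\Psi_{\gamma',p}|^\alpha\,d|\varrho|\le C\ell .
\end{equation}

Next, Lemma \ref{green} yields
$$|\bar F_{\gamma,p}|\le C\sum_xe^{-cg^2r}\Big(\frac{|m_{\gamma,x}|+g^2|j_{\gamma,x}|}{(1+r)^2}+\frac{g^2|J_{\gamma,x}|}{(1+r)^3}\Big),$$
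where $x$ runs over cells and $r=\dist(p,x)$. We raise each summand to the power $\alpha$, maximize over $p\subset Q$ and sum over $Q$. For small $c_0$, including the exponential weight in \eqref{bond}, the first kernel gives at most $C\ell^{-3}g^{4\alpha-6}$ and the second at most $Cg^{6\alpha-6}$. Our choice of $\alpha$ gives $g^{6\alpha-6}\le C\ell^{1/2}$. Thus
\begin{align*}
&\sum_Qe^{c_0g^2\dist(X,Q)}\max_{p\subset Q}|\bar F_{\gamma,p}|^\alpha\\
&\quad\le C\ell^{1/2}\Big(\ell^{-3}\sum_b|j_{\gamma,b}|^\alpha+\ell^{-3}g^{-2\alpha}|m_\gamma|_2^2+g^{2\alpha}\sum_p|J_{\gamma,p}|^\alpha\Big)\le C\ell^{-3/2}a(\gamma).
\end{align*}
Multiplying by \eqref{child} proves the first claim. The second follows from the same pointwise bounds, since $a(j)\le C|j|_1$.
\end{proof}

We can now state our main result.
\begin{theorem}\label{main}
Assume that $\hat D$ is invertible with $\nu\ne0$, let $q\ge1$ and put $k=2\nu q^2$. There are $g_0,c>0$ with the following property. For every $g\in(0,g_0)$ there are $L_g,C_g<\infty$ such that, for all multiples $L\ge L_g$ of $\lfloor g^{-1/12}\rfloor$, we have $Z(0)\ne0$ and the following statements hold.
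\begin{enumerate}[(i)]
\item Every loop $j$ satisfies $e^{-|j|_1}\le|\<W_j\>|\le e^{|j|_1}$.
\item Any two loops $j,j'$ at distance $r\ge2$ satisfy
$$\<W_jW_{j'}\>=\<W_j\>\<W_{j'}\>\exp\Big(-\frac{2\pi i}k\Lk(j,j')+E\Big),$$
where $|E|\le C_g|j|_1|j'|_1e^{-cg^2r}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{stab}, \eqref{ext} and Lemmas \ref{KP} and \ref{tree}, the Mayer series
$$\log\Xi(j)=\sum_{M\ge1}\frac1{M!}\int\phi(\gamma_1,\dots,\gamma_M)\prod_a\cG(\gamma_a)e^{-u(j,\gamma_a)}d\varrho(\gamma_a)$$
converges absolutely when $j$ is zero, a loop, or a sum of two loops. Here $\phi$ is the sum over connected graphs defined in Lemma \ref{tree}. In particular $Z(0)\ne0$.

The difference $\log\Xi(j)-\log\Xi(0)$ is the series for $\log\Xi(0)$ with the insertion $\prod_ae^{-u(j,\gamma_a)}-1$. We have
\begin{equation}\label{ins}
\Big|\prod_ae^{-u(j,\gamma_a)}-1\Big|\le\sum_a\psi(u(j,\gamma_a))\prod_{a'}\max(1,|e^{-u(j,\gamma_{a'})}|).
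\end{equation}
Root each tree at the particle singled out in this sum. Lemma \ref{KP} and \eqref{treesum}, applied with bonds $\bar\psi$ and measure $we^{2a}d|\varrho|$, give
\begin{equation}\label{root}
\begin{split}
&\sum_{M\ge1}\frac1{(M-1)!}\int\bar\psi(j,\gamma_1)\sum_{\text{trees }T}\prod_{\{a,a'\}\in T}\bar\psi(\gamma_a,\gamma_{a'})\prod_aw(\gamma_a)e^{2a(\gamma_a)}d|\varrho|(\gamma_a)\\
&\qquad\le C\ell^{-1/2}|j|_1 .
\end{split}
\end{equation}
Hence $|\log\Xi(j)-\log\Xi(0)|\le|j|_1/2$. Also $\big|\log|\cG(j)|\big|=\frac{g^2}2\<j,Gj\>\le g^{3/2}|j|_1$. This proves (i).

The mixed difference $\log\Xi(j+j')-\log\Xi(j)-\log\Xi(j')+\log\Xi(0)$ carries the product of the insertions for $j$ and $j'$. We bound both by \eqref{ins}. The tree then connects $j$ to $j'$, so the lengths of the bonds and the diameters of the particles add up to at least $r-C\ell$. One spare factor $\prod_ae^{a(\gamma_a)}$ in \eqref{root} pays for the diameters, each of which is at most $C\ell|X_a|$. The other pays for the sum over bonds to $j'$, by the second claim of Lemma \ref{KP}. The mixed difference is thus at most $C_g|j|_1|j'|_1e^{-c_0g^2r}$.

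It remains to compute the Gaussian factor. Write $j'=d^*I'$. As in Lemma \ref{lemG}(ii),
$$-u(j,j')=i\<\bar F_j,I'\>=-g^2\<Gj,j'\>-\frac{2\pi i}k\<\mu^2GS^*j,I'\>.$$
The symbol of $\mu^2G-1$ is that of $G$ times the trigonometric polynomial $\mu^2(1-\hat S^2)-|\hat\xi|^2$, which vanishes at $0$. Hence $\mu^2G-1=\sum_{t=1}^3\nabla_tP_tG$, where $\nabla_t$ is the forward difference and $P_t$ is a finite range convolution.

The cochain $P_tGS^*j$ is closed. Moreover $\nabla_t=d\iota_t+\iota_td$, where $\iota_t$ evaluates a cochain on the cell swept out by a unit translation in direction $t$. Therefore
$$\<\mu^2GS^*j,I'\>=\Lk(j,j')+\sum_t\<\iota_tP_tGS^*j,j'\>.$$
By Lemma \ref{green}, the last sum and $\<Gj,j'\>$ are at most $C|j|_1|j'|_1e^{-cg^2r}$. This proves (ii).
\end{proof}

\section{Wilson fermions}\label{s5}
In this section we take the Wilson--Dirac operator with mass parameter $M$, that is, $T_0=M+3$ and $T_{\pm r}=(-1\pm\sigma_r)/2$. Its symbol is
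$$\hat D(\xi)=M+\sum_r(1-\cos\xi_r)+i\sum_r\sigma_r\sin\xi_r .$$
It is invertible for $M\notin\{0,-2,-4,-6\}$, and $|\n u|$ is the modulus of the degree of the normalized map into $SU(2)$. The preimages of $-1$ are the points $\xi\in\{0,\pi\}^3$ with $M+2t<0$, where $t$ is the number of coordinates equal to $\pi$. Their relative orientations are $(-1)^t$. We recover the values found in \cite{GJK}:
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$M$&$(-2,0)$&$(-4,-2)$&$(-6,-4)$\\\hline
$|\nu|$&$1$&$2$&$1$\\\hline
$|k|$&$2q^2$&$4q^2$&$2q^2$\\\hline
\end{tabular}
\end{center}
Since $\sigma_2D(e^{iq\theta})^T\sigma_2=D(e^{-iq\theta})$, the two determinants in $Z(j)$ are equal. Theorem \ref{main} thus has the following consequence.

\begin{corollary}\label{wilson}
Consider compact lattice QED$_3$ with the Villain action and two identical Wilson fermions of charge $q\ge1$ and mass $M\in(-6,0)\setminus\{-2,-4\}$. For all sufficiently small $g$, the conclusions of Theorem \ref{main} hold with $|k|$ as in the table.
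\end{corollary}

Any even number of flavors is covered by taking $D$ block diagonal. For $q\ge2$ the determinant is unchanged when any angle is shifted by $2\pi/q$, so the perimeter law for unit charges is not caused by pair creation. Without the fermions the same loops obey the area law by \cite{GM}. For $q=1$ and $-2<M<0$, two distant loops linked once acquire the factor $-1$. This is the mutual statistics of the semions predicted for the chiral spin liquid in \cite{WWZ}.

\appendix
\section*{Appendices}
In this part we prove three standard tools in the forms used above.

\section{Comparison of Chern--Simons forms}\label{apA}
A lattice box of side $t$ in bounded dimension is contracted to a corner one coordinate at a time. The associated chain homotopy sends each cell to an integer chain of at most $Ct$ cells. This gives \eqref{fill}.

\begin{lemma}\label{hom}
There are bilinear forms $h=\sum_Qh_Q$ on cochains and $h'=\sum_Qh'_Q$ on coarse cochains with the following properties. The forms $h_Q,h'_Q$ involve only cells of $Q$. The coefficients of $h_Q$ are integers with absolute sum at most $C\ell^4$, and those of $h'_Q$ are real and bounded by $C$. With $F=dA+2\pi n$ and $\Phi=d\Theta+2\pi N$,
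\begin{align}
&\cs(RA,Rn)-\cs(A,n)\notag\\
&\qquad=h(F,F)-4\pi^2h(n,n)+2\pi\big(h(dn,A)-h(A,dn)\big),\label{h1}\\
&\int(W\Theta\wedge W\Phi+2\pi WN\wedge W\Theta)-\cs(\Theta,N)\notag\\
&\qquad=h'(\Phi,\Phi)-4\pi^2h'(N,N)+2\pi\big(h'(dN,\Theta)-h'(\Theta,dN)\big).\label{h2}
\end{align}
\end{lemma}
\begin{proof}
We use the method of acyclic carriers. The products $R(a\cup a')$ and $Ra\cup Ra'$ are dual to chain maps $\Delta,\Delta'$. These send a coarse cell $\sigma$ to chains in $\sigma\times\sigma$, and they agree on vertices.

By induction on the dimension, let $H\sigma$ be the contraction of the box $\sigma\times\sigma$ applied to the cycle $\Delta'\sigma-\Delta\sigma-H\partial\sigma$. Then $\Delta'-\Delta=\partial H+H\partial$ and $|H\sigma|_1\le C\ell^{\dim\sigma+1}$. Put $h_Q(a,a'):=\<a\otimes a',HQ\>$. Summing over $Q$ gives
$$\sum Ra\cup Ra'-\sum a\cup a'=h(da,a')+(-1)^{\deg a}h(a,da').$$
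Apply this to $(A,F)$ and to $(2\pi n,A)$, and add the results to get \eqref{h1}. The same argument on the coarse complex, for the cup product and the cell integrals of $Wa\wedge Wa'$, gives \eqref{h2}.
\end{proof}

\section{The massive Green function}
\begin{lemma}\label{green}
For $L\ge1/|\mu|$ and $t=0,1,2$, the lattice differences of the kernel of $G$ satisfy
$$|\nabla^tG(x)|\le C(1+|x|)^{-1-t}e^{-c|\mu||x|}.$$
\end{lemma}
\begin{proof}
First consider $\Z^3$. For $|\im\xi|\le c|\mu|$ and $\re\xi\in[-\pi,\pi]^3$, the analytic function $\sum_r\hat\xi_r^2+\mu^2\hat S^2$ has modulus at least $c(|\re\xi|+|\mu|)^2$. Shifting the contour in the direction of $x$ gives the exponential factor.

On the shifted contour, the derivatives of order $t'$ of the symbol of $\nabla^tG$ are $O((|\re\xi|+|\mu|)^{t-2-t'})$. After integration by parts, a smooth dyadic piece with $|\re\xi|+|\mu|$ of order $\lambda$ contributes at most $C\lambda^{1+t}(1+\lambda|x|)^{-5}$. Summation over $\lambda$ gives the power. Summation over periodic images preserves the bound, with a smaller $c$.
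\end{proof}

\section{The tree bound}
\begin{lemma}[\cite{PY}, \cite{Ue}]\label{tree}
Let $\psi(u):=|e^{-u}-1|/\max(1,|e^{-u}|)$, which is $2\pi i$-periodic and at most $\min(2,|u|)$. Put
$$\phi(\gamma_1,\dots,\gamma_M):=\sum_{\text{connected graphs}}\ \prod_{\text{edges }\{a,a'\}}(e^{-u(\gamma_a,\gamma_{a'})}-1).$$
If \eqref{stab} holds for all subfamilies, then
$$\Big|\phi(\gamma_1,\dots,\gamma_M)\prod_a\cG(\gamma_a)\Big|\le\prod_aw_0(\gamma_a)\sum_{\text{trees }T}\prod_{\{a,a'\}\in T}\psi(u(\gamma_a,\gamma_{a'})).$$
Furthermore, suppose that a positive measure $\varrho'$ satisfies $\int\bar\psi(\gamma,\gamma')e^{a(\gamma')}d\varrho'(\gamma')\le a(\gamma)$ for all $\gamma$. Then
\begin{equation}\label{treesum}
\sum_{M\ge1}\frac1{(M-1)!}\int\sum_{\text{trees }T}\prod_{\{a,a'\}\in T}\bar\psi(\gamma_a,\gamma_{a'})\,d\varrho'(\gamma_2)\cdots d\varrho'(\gamma_M)\le e^{a(\gamma_1)} .
\end{equation}
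\end{lemma}
\begin{proof}
Order the pairs by $\re u$, breaking ties in a fixed way. Group the connected graphs by their minimal spanning tree $T$. This gives
$$\phi=\sum_T\prod_T(e^{-u}-1)\prod_{E(T)}e^{-u},$$
where $E(T)$ consists of the pairs outside $T$ which are larger than all edges of the path in $T$ between their ends.

Let $T_-$ be the forest of edges of $T$ with $\re u<0$. The pairs in $E(T)$ which join different components of $T_-$ have $\re u\ge0$. Inside a component, every pair with $\re u\ge0$ belongs to $E(T)$. Hence $\prod_{T_-\cup E(T)}|e^{-u}|$ is at most the product of $|e^{-u}|$ over all pairs inside components. Applying \eqref{stab} to each component gives the first inequality.

Let $t_r(\gamma_1)$ be the part of the sum in \eqref{treesum} which comes from trees of depth at most $r$. Then $t_0=1$ and $t_{r+1}(\gamma)=\exp\int\bar\psi(\gamma,\gamma')t_r(\gamma')d\varrho'(\gamma')$. By induction $t_r\le e^a$ for all $r$.
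\end{proof}

\end{document}
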